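# De Giorgi's approximation of wave maps for general targets, and a counterexample to weak compactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geng and Wang proved that the minimizers of De Giorgi's weighted functional converge to weak wave maps when the target is a sphere or $SO(m)$. They asked whether this holds for homogeneous or general compact targets. We prove it for every compact target in space dimension $n\le2$, and in every dimension for a class of targets strictly larger than the homogeneous spaces. For arbitrary targets and dimensions we prove it in the axisymmetric class, and we prove strong convergence wherever a classical solution exists. Our hypothesis on finite-energy data is necessary and sufficient for the minimization problem to make sense. Finally, for $n\ge3$ we show that weak limits of weak wave maps, and even of weakly harmonic maps, need not be solutions.

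## 1. Results

Let $N\subset\mathbb R^L$ be a smooth compact connected submanifold without boundary. Let $P(y)$ be the orthogonal projection onto $T_yN$, and $\Pi$ the nearest-point projection onto $N$. Write
$$D=(\partial_t,\nabla),\qquad \Box=\partial_t^2-\Delta,\qquad \partial^\alpha a\cdot\partial_\alpha b=\nabla a\cdot\nabla b-a_t\cdot b_t .$$
The norm $\|\cdot\|$ is that of $L^2(\mathbb R^n)$. Until Section 6, $\|\cdot\|_p$ and $\iint$ refer to $\mathbb R^{1+n}_+=(0,\infty)\times\mathbb R^n$.

A map $v\in H^1_{\rm loc}(\mathbb R^{1+n}_+;N)$ is a *weak wave map* if
$$\mathcal W(v;X):=\iint\partial^\alpha v\cdot\partial_\alpha\big(P(v)X\big)=0\qquad\text{for all }X\in C_c^\infty(\mathbb R^{1+n}_+;\mathbb R^L).$$
*Finite-energy data* are maps $\phi:\mathbb R^n\to N$ and $\psi\in T_\phi N$ with $E_0:=\frac12(\|\psi\|^2+\|\nabla\phi\|^2)<\infty$. De Giorgi's functional is
$$F_\varepsilon(v)=\iint\frac{e^{-t/\varepsilon}}{2\varepsilon}\big(\varepsilon^2|v_{tt}|^2+|\nabla v|^2\big).$$
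An $N$-valued map is *admissible* if $F_\varepsilon(v)<\infty$, $v(0)=\phi$ and $v_t(0)=\psi$.

### Previous results

De Giorgi [DG] proposed this approximation for semilinear wave equations, and Serra and Tilli [ST] proved its convergence. Geng and Wang [GW] treated $N=\mathbb S^{L-1}$ and $N=SO(m)$, with $\psi\in H^1\cap L^\infty$. They showed that a subsequence of minimizers converges to a weak wave map satisfying the energy inequality. To my knowledge this is the only convergence result for this scheme for wave maps.

Other schemes give global weak solutions for spheres (Shatah [Sh]), for compact homogeneous spaces (Freire [F]), and for all compact targets when $n=2$ (Müller and Struwe [MS]). The last result rests on the weak compactness theorem of Freire, Müller and Struwe [FMS]. Existence for general targets and $n\ge3$ is open [GW].

Weak limits of weakly harmonic maps are known to be weakly harmonic for homogeneous targets (see [Hé]), in dimension two [B, FMS], and for stationary maps (see [L]).

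### New results

**Theorem 1.** *For finite-energy data, admissible maps exist if and only if $\psi\in H^{1/4}\cap L^3$. In that case $F_\varepsilon$ has an admissible minimizer, and $\min F_\varepsilon\le\frac12\|\nabla\phi\|^2+C\varepsilon^{1/4}$ for small $\varepsilon$.*

We use the following condition on the target.

**(H)** The universal cover $\tilde N$ has finitely many Killing fields $Z_j$ that span every tangent space and satisfy $|Z_j(y)|\le C(1+d(y,o))$ for some $o\in\tilde N$.

It holds for all compact homogeneous spaces, with any isometric embedding, and for all compact flat and spherical space forms. It also holds for compact quotients of two-step nilpotent Lie groups with left-invariant metrics. Indeed, the right-invariant field generated by $X$ has length $|X-[\log y,X]|$, which grows at most linearly. Heisenberg nilmanifolds are examples not covered by any compact homogeneous Riemannian manifold.

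For $n\ge3$ write $x=(x',x_n)$. Fix a continuous homomorphism $\iota:SO(n-1)\to O(L)$, possibly trivial, whose image preserves $N$. Call $f$ *axisymmetric* if $f(Ax',x_n)=\iota(A)f(x',x_n)$ for all $A$. For axisymmetric data, we also allow "minimizer" to mean a minimizer among axisymmetric admissible maps. Such minimizers exist.

**Theorem 2.** *Let $n\ge1$ and $N$ be arbitrary. Let $(\phi,\psi)$ be finite-energy data with $\psi\in H^{1/4}\cap L^3$, and let $v_\varepsilon$ be minimizers.*

**(a)** *Every sequence $\varepsilon\to0$ has a subsequence along which $v_\varepsilon-\phi\rightharpoonup v-\phi$ in $H^1((0,T)\times\mathbb R^n)$ for all $T$. The limit is $N$-valued, $t\mapsto Dv(t)\in L^2$ is weakly continuous, $(v,v_t)(0)=(\phi,\psi)$, and $\frac12\|Dv(t)\|^2\le E_0$ for all $t\ge0$.*

**(b)** *Every such limit is a weak wave map in each of these cases:*

1. *$n\le2$;*
2. *$N$ satisfies (H);*
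3. *$n\ge3$ and the $v_\varepsilon$ are minimizers in the axisymmetric class.*

**(c)** *Let $\mathcal K=\{0\le t<T,\ t+|x-x_0|<R\}$. Suppose $u\in C^2(\mathcal K;N)$ is a wave map with data $(\phi,\psi)$ on the base of $\mathcal K$. Then the whole family $v_\varepsilon$ converges to $u$ strongly in $H^1$ on compact subsets of $\mathcal K$.*

**Corollary.** *For all finite-energy data, a global weak wave map with the properties in (a) exists if $N$ satisfies (H), or if the data are axisymmetric and $N$ is arbitrary.*

For $n\ge3$ this goes beyond the existence results listed above.

The last theorem shows that the restrictions in (b) reflect a real failure of weak compactness. Let $g_0$ be the round metric on $\mathbb S^2$, and let $a(y)=y^3+(y^1)^2$ for $y=(y^1,y^2,y^3)\in\mathbb S^2$. At $(y_1,y_2)\in\mathbb S^2\times\mathbb S^2$ put
$$g_\beta=e^{\beta a(y_2)}g_0\oplus e^{\beta a(y_1)}g_0 .$$

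**Theorem 3.** *Let $n\ge3$, let $\beta>0$ be sufficiently small, and let $N=(\mathbb S^2\times\mathbb S^2,g_\beta)$. Let $u:\mathbb R^n\to N$ be any smooth map that is constant outside a ball $B$. Then there are weakly harmonic maps $u_k:\mathbb R^n\to N$, equal to $u$ outside $B$, with $u_k-u\rightharpoonup0$ in $H^1(\mathbb R^n)$.*

Regarded as static maps, the $u_k$ are weak wave maps that conserve energy locally. They also solve the Euler–Lagrange equation of every $F_\varepsilon$. Their limit need not be a wave map. I know of no earlier counterexample to weak compactness for either equation with a smooth compact target.

The $u_k$ have varying initial data and are not claimed to be minimizers. Thus (b) remains open for general targets and nonsymmetric data when $n\ge3$, outside the region covered by (c).

## 2. Proof of Theorem 1

If $I$ is a unit interval, $f\in H^2(I)$ and $|f|\le A$, then
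$$\sup_I|f'|^3+\int_I|f'|^4\le C_A\int_I\big(|f''|^2+|f'|^2\big).\tag{2.1}$$
Indeed, $\sup|f'|^3\le\int|f'|^3+3\int|f'|^2|f''|$. Integration by parts gives $\int|f'|^4\le2A\sup|f'|^3+3A\int|f'|^2|f''|$. Young's inequality then gives (2.1).

**Necessity.** If $v$ is admissible, then $w=v-\phi\in H^2(0,1;L^2)\cap L^2(0,1;H^1)$. Applying (2.1) to $v(\cdot,x)$ and integrating in $x$ gives $\psi\in L^3$. Next apply
$$|f'(0)|^2\le C\int_0^\ell\big(\ell|f''|^2+\ell^{-3}|f|^2\big)$$
to $f=\hat w(\cdot,\xi)$ with $\ell=\langle\xi\rangle^{-1/2}$. This gives
$$\langle\xi\rangle^{1/2}|\hat\psi|^2\le C\int_0^1\big(|\hat w_{tt}|^2+\langle\xi\rangle^2|\hat w|^2\big)\,dt,$$
so $\psi\in H^{1/4}$.

**Sufficiency.** Let $p_s$ be the Poisson kernel, and set
$$Z=(Z_1,Z_2)=t\,p_{t^2}*(\psi,|\psi|).$$
The Fourier multiplier is $te^{-t^2|\xi|}$, and $\psi,|\psi|\in H^{1/4}$. Plancherel's theorem therefore gives $Z_{tt},\nabla Z\in L^2(\mathbb R^{1+n}_+)$.

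Since $|\partial_sp_s|\le np_s/s$, we have $|Z_t|\le Cp_{t^2}*|\psi|=CZ_2/t$. Hence
$$|Z_t|\le C\min(M\psi,1/t)\qquad\text{on }\{|Z|\le1\},$$
where $M$ is the Hardy–Littlewood maximal operator. Moreover
$$\iint\min(M\psi,1/t)^4=\tfrac43\int(M\psi)^3\,dx<\infty .$$
Let $z=\chi(|Z|)Z_1$, where $0\le\chi\le1$ is smooth, equals $1$ near $0$, and vanishes on $[1,\infty)$. Then $|z|\le1$, $z(0)=0$, $z_t(0)=\psi$, and $z_{tt},\nabla z,|z_t|^2\in L^2$.

For small $\lambda>0$ the map $w=\Pi(\phi+\lambda z(t/\lambda,\cdot))$ is admissible, and
$$F_\varepsilon(w)\le C\varepsilon/\lambda+\tfrac12(1+C\lambda)^2\big(\|\nabla\phi\|+C(\lambda^3/\varepsilon)^{1/2}\big)^2 .$$
Taking $\lambda=\sqrt\varepsilon$ gives the stated bound.

For a minimizing sequence, $v_k-\phi$ is bounded in $H^2(0,T;L^2)\cap L^2(0,T;H^1)$ for all $T$. The traces pass to the weak limit, and the constraint passes by Rellich's theorem. Lower semicontinuity gives a minimizer. The whole argument preserves axisymmetry. ∎

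## 3. Estimates for arbitrary targets

In Sections 3–5 we assume only that $v_\varepsilon$ is a minimizer with data $(\phi,\psi_\varepsilon)$, where
$$\psi_\varepsilon\to\psi\ \text{ in }L^2,\qquad \limsup_{\varepsilon\to0}F_\varepsilon(v_\varepsilon)\le\tfrac12\|\nabla\phi\|^2.\tag{3.1}$$
By Theorem 1 this covers Theorem 2.

It also covers the Corollary. Approximate $\psi\in L^2$ by $P(\phi)g_j\in H^1\cap L^\infty$, with $g_j\in C_c^\infty$ axisymmetric if required. Then (3.1) holds if $j=j(\varepsilon)\to\infty$ slowly enough.

Put $e(v)=\frac12|Dv|^2$ and
$$I_\zeta(v)=\iint\zeta_t\,e(v)-\nabla\zeta\cdot(v_t\cdot\nabla v).$$

**Lemma 4.** *As $\varepsilon\to0$, the map $v=v_\varepsilon$ satisfies*
$$\sup_{t\le S\varepsilon}\|v_t(t)-\psi\|\to0\quad\text{for each fixed }S,\tag{3.2}$$
$$\sup_t\|v_t\|^2+\varepsilon\|v_{tt}\|_2^2\le C,\qquad \int_a^b\tfrac12\|Dv\|^2\,dt\le(b-a)(E_0+o(1))+C\varepsilon.\tag{3.3}$$
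*For $0\le\zeta\in C_c^\infty(\mathbb R^{1+n}_+)$,*
$$I_\zeta(v)\ge-C\varepsilon\|\zeta_t\|_\infty-C\int\big(\varepsilon\sup_x|\zeta_{tt}|+\varepsilon^2\sup_x|\zeta_{ttt}|\big)\,dt.\tag{3.4}$$
*If $Y\in T_vN$ is bounded and compactly supported in $\mathbb R^{1+n}_+$, with $DY,Y_{tt}\in L^2$, then*
$$\Big|\iint\partial^\alpha v\cdot\partial_\alpha Y\Big|\le C\varepsilon^{1/2}\|Y_t\|_2+C\varepsilon^{3/2}\|Y_{tt}\|_2.\tag{3.5}$$

*Proof.* **The initial layer.** Let $\rho=e^{-t/\varepsilon}$ and $\delta_\varepsilon=\varepsilon\int\rho\|v_{tt}\|^2dt$. Then
$$2F_\varepsilon(v)=\delta_\varepsilon+\int_0^\infty e^{-s}\|\nabla v(\varepsilon s)\|^2ds,\qquad \sup_{t\le S\varepsilon}\|v_t-\psi_\varepsilon\|^2\le Se^S\delta_\varepsilon .$$
Since $\delta_\varepsilon$ is bounded, $v(\varepsilon s)-\phi\to0$ in $L^2$, locally uniformly in $s$. By weak lower semicontinuity, the lower limit of the integral above is at least $\|\nabla\phi\|^2$. So (3.1) forces $\delta_\varepsilon\to0$, which proves (3.2).

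**Inner variations.** We localize the argument of [ST] in space. For $h\in C_c^\infty(\mathbb R^{1+n}_+)$ and small $s$, the map $v^s(t,x)=v(t+sh(t,x),x)$ is admissible. Indeed,
$$v^s_{tt}=(1+sh_t)^2v_{tt}+sh_{tt}v_t,\qquad \nabla v^s=\nabla v+sv_t\nabla h,$$
with the derivatives of $v$ evaluated at $(t+sh,x)$.

Put $\ell=\frac12(\varepsilon^2|v_{tt}|^2+|\nabla v|^2)$ and $k=\frac12|v_t|^2$. Change variables in $F_\varepsilon(v^s)$, differentiate at $s=0$, and take $h=\zeta/\rho$. This gives
$$\iint-\zeta_t\ell+2(\varepsilon\zeta+\varepsilon^2\zeta_t)|v_{tt}|^2+(\zeta+2\varepsilon\zeta_t+\varepsilon^2\zeta_{tt})k_t+\nabla\zeta\cdot(v_t\cdot\nabla v)=0.\tag{3.6}$$
Equivalently,
$$I_\zeta(v)=\iint\big(2\varepsilon\zeta+\tfrac32\varepsilon^2\zeta_t\big)|v_{tt}|^2-\big(2\varepsilon\zeta_{tt}+\varepsilon^2\zeta_{ttt}\big)k .$$
Thus (3.4) will follow from (3.3).

**The energy.** Let
$$K=\int k\,dx,\quad \mathcal L=\int\ell\,dx,\quad \mathcal D=\varepsilon\|v_{tt}\|^2,\quad V(t)=\int_0^\infty e^{-s}\mathcal L(t+\varepsilon s)\,ds,$$
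and $\mathcal E=V+K-\varepsilon K'$. By a cutoff in $x$, (3.6) holds for $\zeta=\zeta(t)$. Since $V-\varepsilon V'=\mathcal L$, it says that $(1-\varepsilon\partial_t)(\mathcal E'+2\mathcal D)=0$ in distributions. Hence
$$\mathcal E(t)+2\int_0^t\mathcal D=c_0+c_1e^{t/\varepsilon}.$$
Now $\rho V\to0$ as $t\to\infty$. The functions $\rho K$, $\rho K'$ and $\rho\int_0^t\mathcal D$ are integrable; here we use the elementary inequality $\int\rho\|v_t-\psi_\varepsilon\|^2\le4\varepsilon^2\int\rho\|v_{tt}\|^2$. Therefore $c_1=0$, and $\mathcal E$ is nonincreasing.

Integrating $\mathcal E(t+\varepsilon s)\le\mathcal E(t)$ against $e^{-s}ds$ gives
$$K(t)+\int_0^\infty se^{-s}\mathcal L(t+\varepsilon s)\,ds+2\int_0^t\mathcal D\le c_0.\tag{3.7}$$
To estimate $c_0$, average $\mathcal E+2\int_0^t\mathcal D$ over $(0,\theta\varepsilon)$, with $\theta>0$ fixed. On that interval $V\le e^\theta F_\varepsilon(v)$ and $\int_0^t\mathcal D\le e^\theta\delta_\varepsilon$. The average of $\varepsilon K'$ is $(K(\theta\varepsilon)-K(0))/\theta$, which tends to $0$ by (3.2). Letting $\varepsilon\to0$ and then $\theta\to0$ gives $c_0\le E_0+o(1)$.

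The first part of (3.3) follows. Also, (3.7) and (3.1) give $\int_t^{t+\varepsilon}\mathcal L\le C\varepsilon$ for all $t\ge0$. Hence
$$\int_a^b\mathcal L(t+\varepsilon s)\,dt\ge\int_a^b\mathcal L\,dt-C\varepsilon(1+s).$$
Integrating (3.7) over $(a,b)$ proves the second part.

**Outer variations.** By (2.1), $v_t,Y_t\in L^4_{\rm loc}$. So $\Pi(v+sY)$ is admissible for small $s$, and its energy is differentiable in $s$. We obtain
$$\iint\rho\,(\varepsilon^2v_{tt}\cdot Y_{tt}+\nabla v\cdot\nabla Y)=0 .$$
Replacing $Y$ by $Y/\rho$ gives
$$\iint\partial^\alpha v\cdot\partial_\alpha Y=-\iint v_{tt}\cdot(2\varepsilon Y_t+\varepsilon^2Y_{tt}),$$
and (3.5) follows from (3.3).

For axisymmetric minimizers, both variational identities hold for symmetric $\zeta$ and $Y$. Averaging $\zeta$ or $Y$ over $SO(n-1)$ does not change the integrals, so the identities hold for all $\zeta$ and $Y$. ∎

Call a family $X_\varepsilon$ *tame* if its supports lie in a fixed compact subset of $\mathbb R^{1+n}_+$ and
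$$\|X_\varepsilon\|_\infty+\|DX_\varepsilon\|_2+\sqrt\varepsilon\,\|\partial_t^2X_\varepsilon\|_2\le C .$$
By (2.1) and (3.3), tameness is preserved by products and by multiplication with smooth functions of $v_\varepsilon$. Thus (3.5) gives
$$\mathcal W(v_\varepsilon;X_\varepsilon)\to0\qquad\text{for every tame family }X_\varepsilon.\tag{3.8}$$

Set $\Gamma[v]=-\partial_\alpha(P(v))\,\partial^\alpha v$. This vector is normal to $N$ at $v$, because $P(\partial_\alpha P)P=0$. We have
$$\mathcal W(v;X)=\iint\partial^\alpha v\cdot\partial_\alpha X-\Gamma[v]\cdot X.\tag{3.9}$$

## 4. Proof of Theorem 2(a), (c) and (b)2

### Part (a)

By (3.3), a subsequence converges weakly as stated, and almost everywhere. The limit is $N$-valued and satisfies the energy inequality for almost every $t$. The map $t\mapsto v(t)-\phi\in L^2$ is Lipschitz and vanishes at $0$. Hence $\nabla v$ is weakly continuous.

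Let $a\in C_c^\infty([0,\infty))$ and $b\in C_c^\infty(\mathbb R^n;\mathbb R^L)$. Let $0\le\theta\le1$ be smooth, zero near $0$, and one on $[1,\infty)$. For $S\ge1$ put
$$X=\theta(t/(S\varepsilon))\,a(t)b(x),\qquad Y=P(v_\varepsilon)X.$$
For small $\varepsilon$ we have $\|Y_t\|_2\le C+C(S\varepsilon)^{-1/2}$ and $\|Y_{tt}\|_2\le C\varepsilon^{-1/2}+C(S\varepsilon)^{-3/2}$. So $\limsup|\mathcal W(v_\varepsilon;X)|\le CS^{-1/2}$ by (3.5).

Use (3.9), (3.2) and (3.3), and let $\varepsilon\to0$ and then $S\to\infty$. With $m(t)=\langle v_t(t),b\rangle$ we obtain
$$\Big|\int a'm\,dt+a(0)\langle\psi,b\rangle\Big|\le C_b\int|a|\,dt .$$
Thus $m$ has a Lipschitz representative with $m(0)=\langle\psi,b\rangle$. So $v_t$ is weakly continuous and $v_t(0)=\psi$. Weak continuity extends the energy inequality to every $t$. ∎

### Part (c)

We use relative energy, as in the weak–strong uniqueness results [St, W]. It suffices to argue along a subsequence as in (a).

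Put $w=v_\varepsilon-u$, and let $\zeta\ge0$ be smooth with compact support in the interior of $\mathcal K$. Since $I_\zeta(u)=0$ and $\Box u=\Gamma[u]$, integration by parts gives
$$I_\zeta(w)=I_\zeta(v_\varepsilon)+\mathcal W(v_\varepsilon;\zeta u_t)+\iint\zeta\big(\Gamma[v_\varepsilon]\cdot u_t+\Gamma[u]\cdot\partial_tv_\varepsilon\big).$$
The first term is at least $-o(1)$ by (3.4). The second tends to $0$ by (3.8) and approximation of $\zeta u_t$ in $C^1$.

Let $A=P(u)-P(v_\varepsilon)$, so that $|A|\le C|w|$. By normality, the last bracket equals
$$(\Gamma[v_\varepsilon]-\Gamma[u])\cdot Au_t-\Gamma[u]\cdot Aw_t .$$
On compact subsets of $\mathcal K$ we have $|\Gamma[v_\varepsilon]-\Gamma[u]|\le C(|w|+|Dw|+|Dw|^2)$. Since $w$ is bounded, the bracket is $O(|w|^2+|Dw|^2)$ there.

Fix $T'<T$. Let $\chi=f\big(t+(|x-x_0|^2+c^2)^{1/2}\big)$, where $c>0$ and $f\ge0$ is smooth, nonincreasing and zero near $[R,\infty)$. We can arrange that $\chi=1$ on any given compact subset of $\mathcal K$. Note that $\chi_t\le-|\nabla\chi|$. Put
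$$y_\varepsilon(t)=\tfrac12\int\chi\,(|w|^2+|Dw|^2)\,dx.$$
Take $\zeta=\theta(t)\chi$ above, and use also $\partial_t|w|^2=2w\cdot w_t$. This gives
$$\liminf_{\varepsilon\to0}\int(\theta'+C\theta)\,y_\varepsilon\,dt\ge0\qquad\text{for }0\le\theta\in C_c^\infty(0,T').$$
By (3.3), any weak limit of the measures $y_\varepsilon dt$ on $[0,T']$ has a bounded density $y$. It satisfies $y'\le Cy$ in distributions.

By (3.3) and (a),
$$\limsup_{\varepsilon\to0}\int_0^h\|Dv_\varepsilon-Dv(0)\|^2dt\le4hE_0-2\int_0^h\langle Dv(t),Dv(0)\rangle\,dt=o(h).$$
Also $\|v_\varepsilon(t)-\phi\|\le Ct$. Therefore $\int_0^hy=o(h)$, and Gronwall's lemma gives $y=0$. ∎

### Part (b)2

The use of Killing fields follows Hélein [Hé] and Freire [F]. We identify tangent spaces of $\tilde N$ with those of $N$.

Fix a ball $B\Subset\mathbb R^{1+n}_+$. Every map in $H^1(B;N)$ has a lift in $H^1(B;\tilde N)$ [BC]. Let $\tilde v_\varepsilon$ be lifts of $v_\varepsilon$. For $f\in C_c^\infty(\tilde N)$,
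$$D\big(f(\tilde v_\varepsilon)\big)=\nabla f(\tilde v_\varepsilon)\cdot Dv_\varepsilon.\tag{4.1}$$
By Poincaré's inequality and compactness of $N$, after deck transformations $d(\tilde v_\varepsilon,o)$ is bounded in $L^2(B)$. Rellich's theorem, applied to the functions $f(\tilde v_\varepsilon)$, then gives a subsequence converging almost everywhere to a lift $\tilde v$ of $v$. Formula (4.1) passes to the limit.

Choose logarithmic cutoffs $\chi_R\in C_c^\infty(\tilde N;[0,1])$, equal to $1$ on $B_R(o)$, with
$$(1+d(\cdot,o))\,|\nabla\chi_R|\le C/\log R.$$
For $\varphi\in C_c^\infty(B)$, the family $\varphi\,(\chi_RZ_j)(\tilde v_\varepsilon)$ is tangent, and it is tame by (4.1). The Killing equation says that $\xi\cdot dZ_j[\xi]=0$ for every tangent vector $\xi$. Together with (H), it gives
$$\big|\partial^\alpha v_\varepsilon\cdot\partial_\alpha\big((\chi_RZ_j)(\tilde v_\varepsilon)\big)\big|\le C|Dv_\varepsilon|^2/\log R .$$
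Hence (3.8) yields
$$\Big|\iint\partial^\alpha v\cdot(\chi_RZ_j)(\tilde v)\,\partial_\alpha\varphi\Big|\le C\|\varphi\|_\infty/\log R .$$
By mollification, this extends to $\varphi\in H^1\cap L^\infty$ with compact support in $B$.

Choose smooth fields $Z_j^*$ with $\sum_jZ_j\otimes Z_j^*=P$. Given $X\in C_c^\infty(B;\mathbb R^L)$, take $\varphi=(\chi_{R'}Z_j^*)(\tilde v)\cdot X$. Let $R\to\infty$, sum over $j$, and use the Killing equation again. This gives $\mathcal W(v;\chi_{R'}(\tilde v)X)=0$. Letting $R'\to\infty$ gives $\mathcal W(v;X)=0$. ∎

## 5. Proof of Theorem 2(b)1 and (b)3

The compactness theorem of [FMS] does not apply directly. We have no bound on $\|\nabla v_\varepsilon(t)\|$ at fixed times, and our test fields need two time derivatives.

We construct test fields by parallel transport through scales, an idea borrowed from Tao's caloric gauge [T]. We estimate them pointwise in the manner of Hedberg [He]. The removal of a concentration set by capacity follows [FMS].

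Extend $P$ to a smooth, compactly supported, symmetric matrix function on $\mathbb R^L$. The one-form $\mathcal A=P\,dP-dP\,P$ takes values in antisymmetric matrices, and
$$\mathcal W(v;X)=\iint\partial^\alpha v\cdot\big(\partial_\alpha X+\mathcal A(v)[\partial_\alpha v]X\big).\tag{5.1}$$
Fix $\varphi\in C_c^\infty(\mathbb R^{1+n}_+;\mathbb R^L)$ and a compact neighbourhood $\Sigma\subset\mathbb R^{1+n}_+$ of its support. All radii below are small compared with the distance from $\Sigma$ to $\{t=0\}$.

### Step 1. Mollification (any $n$)

Put
$$\kappa=\sqrt\varepsilon,\qquad\sigma=\sigma(r)=\frac{r^2}{r+\kappa},\qquad\mathcal C_r(t,x)=(t-r,t+r)\times B_\sigma(x).$$
Then
$$\sigma\le\min(r,r^2/\kappa),\qquad r\le\sigma+\sqrt{\kappa\sigma},\qquad1\le r\sigma'/\sigma\le2 .$$
In Steps 1 and 2 write $u=v_\varepsilon$. Let $M$ be the maximal operator over these cylinders. It is dominated by the composition of the maximal operators in $t$ and in $x$, so it is bounded on $L^2$ and $L^4$ uniformly in $\kappa$. Set
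$$G=M|Du|+\kappa(M|u_t|)^2+\kappa M|u_{tt}|,\qquad H=(G/\kappa)^{1/2}.$$
By (3.3) and (2.1), $\|G\|_{L^2(\Sigma)}\le C$.

Let $\omega(z,r)$ be the mean oscillation of $u$ on $\mathcal C_r(z)$. Poincaré's inequality gives
$$\omega\le C\big(r\operatorname{avg}|u_t|+\sigma\operatorname{avg}|\nabla u|\big)\le C\big(\sigma\operatorname{avg}|Du|+\sqrt{\kappa\sigma}\operatorname{avg}|u_t|\big).\tag{5.2}$$
Since $\omega$ is bounded, it follows that
$$\omega\le C\min\big(1,\sqrt{\sigma G}\big)\le C\min(1,rH).\tag{5.3}$$

Let $\varrho$ be a mollifier supported in $(-1,1)\times B_1$. For $z=(t,x)$ define
$$U(z,r)=\int\varrho(a,b)\,u(t+ra,x+\sigma b)\,da\,db .$$
Differentiating the kernel gives
$$r|U_r|+r|U_t|+\sigma|\nabla U|+r^2|U_{tt}|+r^2|U_{rt}|\le C\omega .$$
Differentiating $u$ gives $|DU|\le CG$ and $|U_{tt}|\le CH^2$.

We also have $U_r=\int\varrho\,(au_t+\sigma'b\cdot\nabla u)$. Differentiate this in $t$, letting the derivative fall on $u_t$ in the first term and on the kernel in the second. This gives
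$$|U_{rt}|\le CM|u_{tt}|+C\sigma r^{-2}M|\nabla u|\le CH^2 .$$
With $m=\min(H,1/r)$ we conclude that
$$|U_r|+|U_t|\le Cm,\qquad|U_{tt}|+|U_{rt}|\le Cm^2,\qquad|DU|\le C\min(G,1/\sigma).\tag{5.4}$$

For fixed $r$, $U(\cdot,r)$ converges in $C^1(\Sigma)$, as $\varepsilon\to0$, to an ordinary mollification of the limit $v$. So we can choose $r_\varepsilon\to0$ slowly enough that
$$U^0_\varepsilon:=U(\cdot,r_\varepsilon)\to v\qquad\text{strongly in }H^1(\Sigma).$$
Put $\omega_*(z)=\sup_{r\le r_\varepsilon}\omega(z,r)$. By (5.3), $\omega\le C\omega_*^{1/2}(\sigma G)^{1/4}$. Substituting $y=\sigma G$ and using $dr/r\le dy/y$, we get
$$\int_0^{r_\varepsilon}|U_r||DU|\,dr\le C\omega_*^{1/2}G\int_0^\infty y^{1/4}\min(1,1/y)\frac{dy}y\le C\omega_*^{1/2}G.\tag{5.5}$$
In the same way,
$$\int_0^{r_\varepsilon}|U_r|\,dr\le C\sqrt{r_\varepsilon G}.\tag{5.6}$$

### Step 2. The gauge (any $n$)

Let $\Omega_r=\mathcal A(U)[U_r]$ and $\Omega_\alpha=\mathcal A(U)[\partial_\alpha U]$. Write $\Omega^0_\alpha$ for $\Omega_\alpha$ at $r=r_\varepsilon$. Define $Q(z,r)\in SO(L)$ by
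$$\partial_rQ=-\Omega_rQ,\qquad Q(z,r_\varepsilon)=I .$$
In the curvature $\mathcal F_\alpha=\partial_r\Omega_\alpha-\partial_\alpha\Omega_r+[\Omega_r,\Omega_\alpha]$, the second derivatives of $U$ cancel. Thus $\mathcal F_\alpha$ is bilinear in $(U_r,\partial_\alpha U)$, with coefficients depending smoothly on $U$.

A direct computation gives $\partial_r\big(Q^T(\partial_\alpha Q+\Omega_\alpha Q)\big)=Q^T\mathcal F_\alpha Q$. Hence
$$\partial_\alpha Q+\Omega_\alpha Q=Q\Big(\Omega^0_\alpha-\int_r^{r_\varepsilon}Q^T\mathcal F_\alpha Q\,dr'\Big).\tag{5.7}$$
By (5.4) and (5.5), $|DQ|\le CG$. Since $\int_0^\infty m^2dr=2H$, the time component of (5.7) gives $|Q_t|\le CH$. Differentiating that component in $t$ gives
$$|Q_{tt}|\le CH^2+C\int_0^\infty(Hm^2+m^3)\,dr\le CH^2=CG/\kappa .$$

These bounds are uniform in $r$. By (5.6), $Q(\cdot,r)$ converges almost everywhere to some $Q_\varepsilon$ as $r\to0$. The bounds and (5.7) pass to this limit. We conclude that $Q_\varepsilon\varphi$ is tame, that $Q_\varepsilon\to I$ in measure as $\varepsilon\to0$, and that
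$$\big|\partial_\alpha Q_\varepsilon+\mathcal A(v_\varepsilon)[\partial_\alpha v_\varepsilon]Q_\varepsilon-Q_\varepsilon\Omega^0_\alpha\big|\le C\omega_*^{1/2}G.\tag{5.8}$$
Moreover $\Omega^0_\alpha\to\mathcal A(v)[\partial_\alpha v]$ strongly in $L^2(\Sigma)$.

### Step 3. Removing large oscillations ($n=2$)

Fix $\delta>0$ and $\Lambda\ge4$. Call $\mathcal C_r(z)$ *bad* if $z\in\Sigma$, $r\le r_\varepsilon$ and $\omega(z,r)>\delta$. Call it *thin* if $r\le\kappa/\Lambda$, and *thick* otherwise. We construct cutoffs vanishing at the centres of all bad cylinders.

**Thin cylinders.** Let $g=|Dv_\varepsilon|^2+\kappa^2|\partial_tv_\varepsilon|^4$, which is bounded in $L^1_{\rm loc}$. By (5.2),
$$\omega\le C(J^{1/2}+J^{1/4}),\qquad J=\frac1r\int_{\mathcal C_r}g .$$
So a bad cylinder satisfies $r\le C_\delta\int_{\mathcal C_r}g$.

Since $\sigma(2r)\le4\sigma(r)$, Vitali's selection argument applies. It gives countably many disjoint thin bad cylinders, with radii $r_i$ and $\sigma_i$, whose fivefold dilates contain the centres of all thin bad cylinders. In particular $\sum r_i\le C_\delta$.

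Choose smooth functions $0\le h_i\le1$ equal to $1$ on these dilates. Take $h_i$ to be the product of a time cutoff at scale $r_i$ and a logarithmic space cutoff between the radii $5\sigma_i$ and $5\sqrt\Lambda\,\sigma_i$. Using $\sigma_i\le r_i/\Lambda$ and $\kappa\sigma_i\le r_i^2$, we get
$$\|Dh_i\|_2^2\le\frac{Cr_i}{\log\Lambda},\qquad\kappa^2\iint\big(|\partial_t^2h_i|^2+|\partial_th_i|^4\big)\le C\Lambda r_i,\qquad|\operatorname{supp}h_i|\le C\kappa^2r_i .$$

Let $\zeta^1_\varepsilon=f(\sum h_i^4)$, where $0\le f\le1$ is smooth, $f(0)=1$, and $f=0$ on $[1,\infty]$. Hölder's inequality on the set $\{\sum h_i^4\le1\}$ gives
$$|D\zeta^1_\varepsilon|^2\le C\sum|Dh_i|^2,\qquad|\partial_t^2\zeta^1_\varepsilon|^2\le C\sum\big(|\partial_t^2h_i|^2+|\partial_th_i|^4\big),$$
first for finite sums and then in the limit.

Thus $\zeta^1_\varepsilon$ vanishes at all centres of thin bad cylinders and tends to $1$ in measure. Multiplication by it preserves tameness, and
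$$\|D\zeta^1_\varepsilon\|_2^2\le C_\delta/\log\Lambda.\tag{5.9}$$

**Thick cylinders.** Here $r\le(1+\Lambda)\sigma$. By (5.2), a thick bad cylinder centred at $z_0=(t_0,x_0)$ satisfies
$$\frac1r\int_{\mathcal C_r(z_0)}e(v_\varepsilon)\ge c(\delta,\Lambda)>0.\tag{5.10}$$
Fix a small $R\ge2r$. Take $0\le b\in C_c^\infty(-2,2)$ with $b=1$ on $[-1,1]$. Define a compactly supported function $\theta\ge0$ by
$$\theta'(t)=R^{-1}b\big((t-t_0+3R)/R\big)-r^{-1}b\big((t-t_0)/r\big).$$
Put $d=t_0+3r-t$ and $\chi=f_1(|x-x_0|/d)$. Here $f_1$ is smooth and nonincreasing, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$.

On the support of $\theta$ we have $d\ge r$, $\chi_t\le-|\nabla\chi|$, and $|\partial_t^j(\theta\chi)|\le Cd^{-j}$ for $j\le3$. For small $\varepsilon$ we also have $r\ge\varepsilon$. So (3.4) gives
$$\iint\theta'\chi\,e(v_\varepsilon)\ge I_{\theta\chi}(v_\varepsilon)\ge-C\varepsilon/r,$$
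and therefore
$$\frac1r\int_{\mathcal C_r(z_0)}e(v_\varepsilon)\le\frac CR\int_{B_{15R}(z_0)}e(v_\varepsilon)+C\Lambda\sqrt\varepsilon.\tag{5.11}$$

Pass to a subsequence along which $e(v_\varepsilon)\,dz$ converges weakly to a Radon measure $\mu$. Let $S\subset\Sigma$ be the compact set of limit points, as $\varepsilon\to0$, of centres of thick bad cylinders. By (5.10) and (5.11), $\mu(\bar B_{16R}(z))\ge cR$ for all $z\in S$ and all small $R$. Vitali's lemma gives $\mathcal H^1(S)<\infty$.

A subset of $\mathbb R^3$ with finite $\mathcal H^1$ measure has zero $2$-capacity [EG, §4.7.2]. Hence there are smooth functions $0\le\zeta^0\le1$, vanishing near $S$, with $\|1-\zeta^0\|_{H^1}$ arbitrarily small. For small $\varepsilon$, such a function vanishes at all centres of thick bad cylinders.

### Step 4. Conclusion for $n\le2$

Let $n=2$ and $\zeta_\varepsilon=\zeta^0\zeta^1_\varepsilon$. At points of $\Sigma$ where $\zeta_\varepsilon\ne0$ we have $\omega_*\le\delta$. Apply (3.8) to the tame family $\zeta_\varepsilon Q_\varepsilon\varphi$. By (5.1) and (5.8),
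$$\Big|\iint\zeta_\varepsilon\,\partial^\alpha v_\varepsilon\cdot Q_\varepsilon\big(\partial_\alpha\varphi+\Omega^0_\alpha\varphi\big)\Big|\le C\sqrt\delta+C\|D\zeta_\varepsilon\|_2+o(1).$$
The factor paired with $\partial^\alpha v_\varepsilon$ converges strongly in $L^2$. Using (5.9), we obtain
$$\Big|\iint\zeta^0\,\partial^\alpha v\cdot\big(\partial_\alpha\varphi+\mathcal A(v)[\partial_\alpha v]\varphi\big)\Big|\le C\sqrt\delta+C\|D\zeta^0\|_2+\frac{C_\delta}{\sqrt{\log\Lambda}} .$$
Let $\zeta^0\to1$, then $\Lambda\to\infty$, then $\delta\to0$. This gives $\mathcal W(v;\varphi)=0$.

For $n=1$, regard $v_\varepsilon$ as independent of a second space variable. Integrating Lemma 4 over a bounded interval in that variable gives all the local estimates used above. So the same proof applies.

### Step 5. The axisymmetric case

First let $\Sigma$ avoid the axis $\{x'=0\}$. Steps 1 and 2 are unchanged.

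Put $q(x)=(|x'|,x_n)$. The functions $|Dv_\varepsilon|$ and $|\partial_tv_\varepsilon|$ depend only on $(t,q)$. For a nonnegative function of $(t,q)$, the average over $\mathcal C_r(t,x)$ is at most $C$ times the average over the three-dimensional cylinder with the same radii centred at $(t,q(x))$. Moreover $|\nabla(f\circ q)|=|\nabla f|\circ q$. Finally, $dx$ pushes forward to $c|x'|^{n-2}dq$, which is comparable to $dq$ on the region concerned.

We can therefore carry out Step 3 in the variables $(t,q)\in\mathbb R^3$, and pull back the cutoffs and test functions by $q$. Step 4 then gives $\mathcal W(v;\varphi)=0$.

The axis has codimension at least two. So there are uniformly bounded smooth cutoffs that vanish near it and tend to $1$ in $H^1_{\rm loc}$. They remove the restriction on $\operatorname{supp}\varphi$. This completes the proofs of Theorem 2 and the Corollary. ∎

## 6. Proof of Theorem 3

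In this section $n\ge3$ and all norms are over $\mathbb R^n$. Embed $N$ isometrically in some $\mathbb R^L$. The tension of a smooth map is $\tau(u)=P(u)\Delta u$.

We repeatedly reduce $\|\tau(u)\|_1$ by a fixed factor, in the spirit of convex integration [MŠ]. Each step inserts many small bubbles, at the critical density of Cioranescu and Murat [CM]. For other constructions of irregular weakly harmonic maps, see [R, Z].

Let $\Phi=-c_n|x|^{2-n}$, with $\Delta\Phi=\delta_0$. A *block at* $(p,\xi)\in TN$ is a smooth map $w:\mathbb R^n\to N$ such that
$$|\nabla^j(w-p-\xi\Phi)|=O(|x|^{1-n-j})\quad\text{as }|x|\to\infty,\qquad j=0,1,2 .$$
For a block, $|\Delta w|+|\nabla w|^2\in L^1$. Replacing $w$ by $w(\cdot/s)$ multiplies both $\xi$ and $\|\tau(w)\|_1$ by $s^{n-2}$. If $\gamma$ is a smooth curve in $N$ and $\rho\in C_c^\infty$, then $\gamma(\Phi*\rho)$ is a block at $(\gamma(0),\gamma'(0)\int\rho)$.

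Call a unit vector $f\in T_pN$ *reducible* if there is a block $w$ at some $(p,\xi)$ with
$$|f-\xi|+\|\tau(w)\|_1<1 .$$

**Lemma 5.** *If $f\in T_pN$ is reducible, there are $\eta,\delta,C>0$ with the following property. Let $u$ be a smooth map from a closed cube $K$ to $N$. Suppose that $|u-p|\le\delta$ and $|\tau(u)-\lambda f|\le\eta\lambda$ on $K$, for some constant $\lambda>0$. Then there is a smooth map $u':K\to N$, equal to $u$ near $\partial K$ and arbitrarily close to $u$ in $L^2$, with*
$$\int_K|\tau(u')|\le(1-\eta)\int_K|\tau(u)|,\qquad\int_K|\nabla u'-\nabla u|^2\le C\int_K|\tau(u)| .$$

*Proof.* Choose $w$, $\xi$ and $\eta>0$ with $|f-\xi|+\|\tau(w)\|_1\le1-5\eta$.

**Insertion.** Divide $K$ into $k^n$ cubes of side $d$, with centres $x_i$. Define $s$ by $s^{n-2}=\lambda d^n$. Then $s/d\to0$ as $k\to\infty$, and $k^ns^{n-2}=\lambda|K|$. Take $\chi\in C_c^\infty((-\frac12,\frac12)^n;[0,1])$ equal to $1$ near $0$, and set
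$$\chi_i=\chi\Big(\frac{x-x_i}d\Big),\qquad w_i=w\Big(\frac{x-x_i}s\Big),\qquad b_k=\sum_i\chi_i(w_i-p).$$
By the decay of $w-p$, the functions $b_k$ are uniformly bounded and tend to $0$ in measure. Also
$$\|\nabla b_k\|_1\to0,\qquad\limsup_k\|\nabla b_k\|_2^2\le C_w\lambda|K| .$$

Let $m=2\nabla\chi\cdot\nabla\Phi+\Phi\Delta\chi$, extended periodically. It is smooth, and its mean is $-1$ because $\Delta(\chi\Phi)=\delta_0+m$ on the unit cube. The asymptotics of $w$ give, uniformly on $K$,
$$\Delta b_k=\sum_i\chi_i\Delta w_i+\lambda\xi\,m_k+o(1),\qquad m_k=m\big((x-x_1)/d\big).$$

**Correction.** Let $c$ be a smooth periodic solution of $\Delta c=-1-m$. Take $\vartheta\in C_c^\infty(\operatorname{int}K;[0,1])$, and put $c_k=\lambda\xi d^2\,\vartheta\,c((x-x_1)/d)$. Then $c_k\to0$ in $C^1$, and
$$\Delta(b_k+c_k)=\sum_i\chi_i\Delta w_i-\lambda\xi+\lambda\xi(1-\vartheta)(1+m_k)+o(1).\tag{6.1}$$

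Let $y_k=u+b_k+c_k$. Where $\chi_i=1$ we have $|y_k-w_i|\le\delta+o(1)$. Outside these sets, $y_k-u=o(1)$ uniformly. So for small $\delta$ and large $k$, the map $u_k=\Pi(y_k)$ is defined and smooth. It equals $u$ near $\partial K$ and tends to $u$ in $L^2$. Moreover
$$\limsup_k\int_K|\nabla u_k-\nabla u|^2\le C_w\lambda|K| .$$

**The new tension.** By the chain rule,
$$\tau(\Pi(y))=T_1(y)\Delta y+T_2(y)(\nabla y,\nabla y),$$
with smooth coefficients and $T_1=P$ on $N$. Insert $y_k$ and use (6.1). There are four groups of terms.

- The expression $T_1(y_k)(\Delta u-\lambda\xi)+T_2(y_k)(\nabla u,\nabla u)$ converges in $L^1$ to $P(u)(\tau(u)-\lambda\xi)$. The length of this vector is at most $\lambda(\eta+|f-\xi|)$.
- The mixed gradient terms, the terms containing $\nabla c_k$, and the $o(1)$ term tend to $0$ in $L^1$.
- The term containing $1-\vartheta$ has $L^1$ norm at most $C_w\lambda\int_K(1-\vartheta)$.
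- There remains $T_1(y_k)\sum_i\chi_i\Delta w_i+T_2(y_k)(\nabla b_k,\nabla b_k)$. Where $\chi_i=1$, this differs from $\tau(w_i)$ by at most $C(\delta+o(1))(|\Delta w_i|+|\nabla w_i|^2)$. Outside these sets it tends to $0$ uniformly. So its $L^1$ norm is at most $\lambda|K|(\|\tau(w)\|_1+C_w\delta)+o(1)$.

Choose $\delta$ small depending on $w$ and $\eta$, and choose $\vartheta$ close to $1$ in $L^1$. Then
$$\limsup_k\int_K|\tau(u_k)|\le(1-3\eta)\lambda|K|<(1-\eta)^2\lambda|K| .$$
Since $\int_K|\tau(u)|\ge(1-\eta)\lambda|K|$, we can take $u'=u_k$ with $k$ large. ∎

**Lemma 6.** *Let $\gamma$ be a unit-speed geodesic. If $\gamma'(s_0)$ is reducible for some $s_0<0$, then $\gamma'(0)$ is reducible.*

*Proof.* Take $0\le\rho\in C_c^\infty$ with $\int\rho=1$ and $\rho(0)>0$. Rescale it, keeping its integral fixed, so that $h=\Phi*\rho$ satisfies $h(0)=s_0$.

Then $w=\gamma(h)$ is a block at $(\gamma(0),\gamma'(0))$. Its tension is $\tau(w)=\rho\,\gamma'(h)$, so $\|\tau(w)\|_1=1$. Apply Lemma 5 on a small cube centred at $0$, with $\lambda=\rho(0)$. The result is a block at $(\gamma(0),\gamma'(0))$ whose tension has $L^1$ norm less than $1$. ∎

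**Lemma 7.** *For small $\beta>0$, every unit tangent vector of $(\mathbb S^2\times\mathbb S^2,g_\beta)$ is reducible.*

*Proof.* Fix $p=(p_1,p_2)$. The constants below are independent of $p$ and of small $\beta$. Let $\tau_0$ and $\operatorname{grad}$ refer to the round sphere. The first variation of the energy shows that the tension of $w=(w_1,w_2)$ has components
$$\tau_i=\tau_0(w_i)+\beta\,\nabla(a(w_j))\cdot\nabla w_i-\frac\beta2e^{\beta(a(w_i)-a(w_j))}|\nabla w_j|^2\operatorname{grad}a(w_i),\tag{6.2}$$
where $\{i,j\}=\{1,2\}$.

**A ring of bubbles.** Use a stereographic coordinate on $\mathbb S^2$ in which $p_1=0$. For large $R$ define a smooth map $\mathbb C\to\mathbb S^2$ by
$$\omega_R(\zeta)=\chi(|\zeta|/R)/\zeta,$$
where $\chi$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Then $|\nabla\omega_R|\le C(1+|\zeta|)^{-2}$. The tension of $\omega_R$ is $O(R^{-3})$ and is supported in $\{R\le|\zeta|\le2R\}$.

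Set
$$\Theta(x)=\omega_R(|x'|-4R+ix_n),\qquad\mathcal E=\int|\nabla\Theta|^2\asymp R^{n-2}.$$
This map is smooth and equals $p_1$ outside a compact set. Its tension is $\tau_0(\omega_R)+\frac{n-2}{|x'|}\partial_1\omega_R$. Therefore
$$\|\tau_0(\Theta)\|_1\le C\mathcal E\,R^{-1}\log R .$$
On every ball of radius $r$ we have $\int_{B_r}|\nabla\Theta|^2\le C\min(r^n,r^{n-2},R^{n-2})$. Hence $h=\Phi*|\nabla\Theta|^2$ satisfies
$$\|h\|_\infty\le C\log R,\qquad\int|\nabla h|^2=-\int h|\nabla\Theta|^2\le C\mathcal E\log R .$$

**The block.** Let $\varsigma$ be the round geodesic with $\varsigma(0)=p_2$ and $\varsigma'(0)=\frac12\operatorname{grad}a(p_2)$. Put
$$w=(\Theta,\varsigma(\beta h)),\qquad e=\big(0,\tfrac12\operatorname{grad}a(p_2)\big).$$
Then $w$ is a block at $(p,\beta\mathcal Ee)$.

We have $\tau_0(w_2)=\beta|\nabla\Theta|^2\varsigma'(\beta h)$. This cancels the last term of $\tau_2$ in (6.2), up to an error $C\beta^2(1+|h|)|\nabla\Theta|^2$. Since $|\nabla w_2|\le C\beta|\nabla h|$, we obtain
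$$|\tau(w)|\le C|\tau_0(\Theta)|+C\beta^2\big((1+|h|)|\nabla\Theta|^2+|\nabla h|^2\big).$$
Take $R=\beta^{-2}$. Then $\|\tau(w)\|_1\le C\mathcal E\beta^2|\log\beta|$. By rescaling, for every $\mu>0$ there is a block at $(p,\mu e)$ whose tension has $L^1$ norm at most $C\mu\beta|\log\beta|$.

For a unit vector $f=(f_1,f_2)$ we have
$$|f-\mu e|=1-\tfrac\mu2e^{\beta a(p_1)}\,da(f_2)+O(\mu^2).$$
The two factors play symmetric roles. Taking $\mu$ small, we conclude that there is a constant $C_1$ such that
$$f\text{ is reducible whenever }\max_{i=1,2}da(f_i)>C_1\beta|\log\beta|.\tag{6.3}$$

**All directions.** The function $a$ is nonconstant on every great circle. Indeed, if it were constant on one, its odd part $y^3$ would vanish there. But $(y^1)^2$ is nonconstant on the equator.

For a unit-speed geodesic $\gamma=(\gamma_1,\gamma_2)$ of $g_\beta$, consider
$$\max_{i=1,2}\ \max_{-10\le s\le-1}(a\circ\gamma_i)'(s).$$
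When $\beta=0$, one component has speed at least $2^{-1/2}$. It runs through a whole great circle during this interval, because $2\sqrt2\pi<9$. So the maximum is positive.

The maximum depends continuously on $\beta$ and on the initial vector. By compactness it is bounded below by a positive constant, uniformly for small $\beta$. Thus, for small $\beta$, every unit-speed geodesic satisfies the condition in (6.3) at some negative time. Lemma 6 completes the proof. ∎

**Proof of Theorem 3.** By Lemma 7, each unit vector $(p,f)$ has constants $\delta,\eta$ as in Lemma 5. Finitely many of the sets
$$\{(p',f'):|p'-p|<\delta,\ |f'-f|<\eta\}$$
cover the unit tangent bundle. Let $\eta_0$ be the smallest $\eta$, and $C_0$ the largest $C$, in this finite family.

Let $u$ be smooth and constant outside $B$. Near any point $x_0$ with $\tau(u)(x_0)\ne0$, the hypotheses of Lemma 5 hold for a member of the family, with $\lambda=|\tau(u)(x_0)|$. A fine grid therefore provides finitely many cubes in $B$, with disjoint interiors, on which Lemma 5 applies and which carry at least half of $\|\tau(u)\|_1$.

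Modifying $u$ on these cubes gives a smooth map $u'$ that equals $u$ outside $B$, is arbitrarily close to $u$ in $L^2$, and satisfies
$$\|\tau(u')\|_1\le(1-\eta_0/2)\|\tau(u)\|_1,\qquad\|\nabla u'-\nabla u\|_2^2\le C_0\|\tau(u)\|_1 .$$
The constants $\eta_0$ and $C_0$ do not depend on $u$.

Fix $k$ and iterate, making the $L^2$ change at step $j$ smaller than $2^{-j}/k$. The gradient increments decay geometrically in $L^2$. So the iterates converge strongly in $H^1_{\rm loc}$ to an $N$-valued map $u_k$. Their tensions tend to $0$ in $L^1$, and strong convergence gives
$$\int\nabla u_k\cdot\nabla\big(P(u_k)X\big)=0\qquad\text{for all }X\in C_c^\infty(\mathbb R^n;\mathbb R^L).$$
Thus $u_k$ is weakly harmonic. Finally,
$$\|u_k-u\|_2\le1/k,\qquad\|\nabla u_k-\nabla u\|_2\le C\|\tau(u)\|_1^{1/2},$$
with $C$ independent of $k$. Hence $u_k-u\rightharpoonup0$ in $H^1$. ∎
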